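\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}

\title[Anosov deformations in nonpositive curvature]
{Anosov deformations of nonpositively curved manifolds and flat-convex functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the fundamental group of a closed nonpositively curved manifold is
Gromov hyperbolic if and only if the unit tangent bundle carries a smooth function
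that is strictly convex in the direction of every perpendicular parallel Jacobi
field. We deduce that, in every dimension, flat planes are the only obstruction to
deforming a smooth metric of nonpositive curvature into Finsler metrics with Anosov
geodesic flow. The deformation is given by a single symmetric tensor field.

In particular, the unit tangent bundle of every closed nonpositively curved manifold
with hyperbolic fundamental group supports a contact Anosov flow, and the action of
the group on pairs of distinct boundary points is smooth and symplectic for a
suitable smooth structure.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Flat-convex functions}
Anosov \cite{An} proved that the geodesic flow of a closed negatively curved manifold
is uniformly hyperbolic. Two theorems of Eberlein describe what remains of
hyperbolicity on a closed Riemannian manifold $(M,g)$ whose sectional curvature $K$
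is only nonpositive. To state them, call an orthonormal pair $(v,w)$ of tangent
vectors a \emph{flat pair} if
\[ K(\dot\gamma_v(t),w(t))=0 \quad\text{for all } t\in\R, \]
where $\gamma_v$ is the geodesic with initial velocity $v$ and $w(t)$ is the parallel
field along it with $w(0)=w$. The first theorem says that the geodesic flow is Anosov
exactly when there is no flat pair \cite{Eb73}. The second, in modern terms, says
that $\pi_1(M)$ is Gromov hyperbolic exactly when the universal cover contains no
\emph{flat plane}, that is, no isometrically embedded copy of $\R^2$; see \cite{Eb72}
and \cite[III.H.1.5]{BH}.

These conditions are far apart. A manifold without flat planes may contain flat
strips, or large open sets on which the curvature vanishes, and we will make no
assumption on the size or regularity of its set of flat pairs. Our first result is
that the absence of flat planes is nevertheless equivalent to an infinitesimal
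property of this set.

Given an orthonormal pair $(v,w)$, let $v_s$ be the parallel transport of $v$ along
the geodesic $s\mapsto\exp(sw)$. For a smooth function $h$ on the unit tangent bundle
$SM$, put
\[ h'(v,w)=\frac{d}{ds}\Big|_{s=0}h(v_s),\qquad
   h''(v,w)=\frac{d^2}{ds^2}\Big|_{s=0}h(v_s). \]
We call $h$ \emph{flat-convex} if $h''(v,w)>0$ for every flat pair $(v,w)$.

\begin{theorem}[Existence of flat-convex functions]\label{thm:convex}
A closed Riemannian manifold of nonpositive curvature admits a flat-convex function
if and only if its fundamental group is Gromov hyperbolic.
\end{theorem}

A function on $SM$ is a first order variation of $g$ among Finsler metrics. We will
see that a flat-convex variation makes the geodesic flow Anosov.

\subsection{Anosov deformations}
Call a Riemannian or Finsler metric \emph{Anosov} if its geodesic flow is. The
classical examples of nonpositively curved manifolds without Anosov metrics all have
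flat planes in their universal covers (see \cite[Section 4.1]{BuMa}). The problem we
consider is whether this is the only obstruction: if $\pi_1(M)$ is hyperbolic, does
$M$ carry an Anosov metric, and can one be found close to $g$? This is a dynamical
form of the old question of whether such a manifold can be negatively curved.

For surfaces the answer is positive, by the Ricci flow \cite{JR}. This is a case of
the conjecture of Jane and Ruggiero that, in genus at least two, Anosov metrics are
dense among metrics without conjugate points; see \cite{GR,DV} for recent work. In
dimension three, geometrization provides an Anosov metric, though not one close to
$g$. In every dimension, Ruggiero \cite{Ru} identified the Anosov metrics with the
$C^2$ interior of the set of metrics without conjugate points, but this does not say
when that interior is nonempty. In dimensions four and higher, we know of no
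published result that produces an Anosov flow of any kind on $SM$ under our
hypotheses.

We solve the problem in all dimensions in the class of Finsler metrics. These are
always assumed smooth and strongly convex off the zero section, and $F$ is
\emph{reversible} if $F(-v)=F(v)$.

\begin{theorem}[Anosov deformations]\label{thm:main}
Let $(M,g)$ be a closed Riemannian manifold of nonpositive curvature. The following
are equivalent.
\begin{enumerate}
\item The group $\pi_1(M)$ is Gromov hyperbolic.
\item There are $k\geq1$ and a smooth symmetric $2k$-tensor field $P$ on $M$ such
that the reversible Finsler metric
\[ F_\eps(v)=\big(|v|^{2k}+\eps P(v,\dots,v)\big)^{1/2k} \]
is Anosov for all sufficiently small $\eps>0$.
\item The manifold $M$ carries an Anosov Finsler metric.
\end{enumerate}
\end{theorem}

The new implication is $(1)\Rightarrow(2)$. It shows that $g$ is a $C^\infty$ limit
of Anosov Finsler metrics, and that $SM$ supports a contact Anosov flow. The
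implication $(3)\Rightarrow(1)$ is a standard consequence of a theorem of Klingenberg
\cite{Kl}, as extended by G.~and M.~Paternain \cite{PP}, and we include the argument.

Our proof gives no control on $k$. In particular it does not settle the Riemannian
form of the problem.

\begin{question}
Can one always take $k=1$ in Theorem \ref{thm:main}?
\end{question}

\begin{rem}
A Finsler perturbation can treat different geodesics through a point independently,
while a Riemannian one cannot. The same distinction appears in the work of Knieper and
Schulz \cite{KS}, who characterize Anosov metrics by their closed geodesics for
Finsler metrics in all dimensions, and for Riemannian metrics on surfaces.
\end{rem}

\subsection{Application 1: Pairs of boundary points}
Gromov \cite{Gr} associated to every hyperbolic group $\Gamma$ a topological geodesic
flow (see also \cite{Mi}), whose orbit space is the set $\partial^2\Gamma$ of ordered
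pairs of distinct boundary points. For a negatively curved manifold, this set is the
space of geodesics of the universal cover, which is a symplectic manifold. In
nonpositive curvature it is only the quotient of that space obtained by collapsing
all flat strips. Theorem \ref{thm:main} restores the smooth structure.

\begin{corollary}\label{cor:boundary}
Let $\Gamma$ be the fundamental group of a closed Riemannian manifold of nonpositive
curvature. If $\Gamma$ is hyperbolic, then $\partial^2\Gamma$ has a
$\Gamma$-invariant structure of $C^\infty$ symplectic manifold, compatible with its
topology.
\end{corollary}

\subsection{Application 2: Families of metrics}
Farrell and Ontaneda \cite{FO} showed that the space of nonpositively curved metrics
on a manifold with hyperbolic fundamental group can have nontrivial topology. Since
flat-convex functions form a convex set, this topology is no obstacle to carrying out
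our deformation with parameters.

\begin{theorem}[Deformation of families]\label{thm:families}
Suppose that $M$ is closed and $\pi_1(M)$ is hyperbolic. Let $(g_b)_{b\in B}$ be a
family of nonpositively curved metrics on $M$, indexed by a compact metric space and
continuous in the $C^\infty$ topology. Let $B_0\subset B$ be a closed set over which
$g_b$ is Anosov. Then there is a continuous family of reversible Finsler metrics
$F_{b,\eps}$, for $b\in B$ and $0\leq\eps\leq\eps_0$, with $\eps_0>0$, that is Anosov
when $\eps>0$ and equals the norm of $g_b$ when $\eps=0$ or $b\in B_0$.
\end{theorem}

For example, two negatively curved metrics that are connected through nonpositively
curved ones are also connected through Anosov Finsler metrics.

\subsection{Outline of the article}
Section \ref{sec:main} begins with a lemma showing that the geodesics obtained by
translating a flat pair stay parallel to second order. We use it to prove Theorem
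\ref{thm:convex}, and then obtain Theorem \ref{thm:main} from the second variation of
the energy. The two applications are proved in Section \ref{sec:app}.

\section{Proofs of Theorems \ref{thm:convex} and \ref{thm:main}}\label{sec:main}

Throughout, $(M,g)$ is a closed connected $C^\infty$ Riemannian manifold of dimension
at least two with $K\leq0$. We denote its universal cover by $X$, the deck group by
$\Gamma$, and the geodesic flow on $SM$ or $SX$ by $\phi_t$. We use two standard
properties of $X$. For $y\in X$, the function $d_y^2=d(y,\cdot)^2$ is smooth and
satisfies $\Hess d_y^2\geq2g$. The nearest point projection to a closed convex set is
$1$-Lipschitz.

Our sign convention is $R(a,b)=\nabla_a\nabla_b-\nabla_b\nabla_a-\nabla_{[a,b]}$, and
we write $R(a,b,c,d)=\langle R(a,b)c,d\rangle$. Thus $K(v,w)=R(w,v,v,w)$ for an
orthonormal pair.

\subsection{Flat pairs}
Let $\cP$ be the set of flat pairs of $M$. It is compact, and invariant under
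$(v,w)\mapsto(\phi_tv,w(t))$. The operator $u\mapsto R(u,v)v$ is symmetric and
negative semidefinite, so for an orthonormal pair
\begin{equation}\label{eq:kernel}
K(v,w)=0\quad\Longrightarrow\quad R(w,v)v=0\ \text{ and }\ R(w,v)w=0.
\end{equation}
In particular, $w(t)$ is a Jacobi field when $(v,w)$ is a flat pair.

A flat pair need not be tangent to a flat strip. The following lemma says that, to
second order, it behaves as if it were.

\begin{lemma}\label{lem:jet}
Let $(v,w)$ be a flat pair. Set $\Theta(s,t)=\gamma_{v_s}(t)$, $S=\partial_s\Theta$
and $T=\partial_t\Theta$. Along $s=0$ we have
\[ S=w(t),\qquad D_sS=0,\qquad D_sT=0,\qquad D_s^2T=0. \]
Consequently, for every $t$ and every smooth function $f$ on $SM$ or $SX$,
\begin{equation}\label{eq:commute}
(f\circ\phi_t)'(v,w)=f'(\phi_tv,w(t)),\qquad
(f\circ\phi_t)''(v,w)=f''(\phi_tv,w(t)).
\end{equation}
\end{lemma}

\begin{proof}
We first show that every flat pair satisfies
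\begin{equation}\label{eq:bianchi}
(\nabla_wR)(w,v)v=0.
\end{equation}
For any vector $u$, the second Bianchi identity gives
\[ (\nabla_wR)(w,v,v,u)+(\nabla_vR)(w,v,u,w)+(\nabla_uR)(w,v,w,v)=0. \]
The middle term vanishes because, by \eqref{eq:kernel}, the field
$R(w(t),\dot\gamma_v)w(t)$ is identically zero along $\gamma_v$. The last term is, up
to sign, the derivative of $K(v,w)$ when the pair is parallel transported in the
direction $u$. It vanishes because $K$ attains its maximum at $(v,w)$. This proves
\eqref{eq:bianchi}.

For each $s$, the field $S$ satisfies the Jacobi equation
\begin{equation}\label{eq:jacobi}
D_t^2S+R(S,T)T=0,
\end{equation}
and $D_tS=D_sT$ vanishes along $t=0$. Hence $S(0,t)=w(t)$, and so $D_sT=D_tS=0$ along
$s=0$. Put $Z=D_sS$. Commuting derivatives gives
\begin{equation}\label{eq:swap}
D_s^2T=D_sD_tS=D_tZ+R(S,T)S
\end{equation}
and
\[ D_sD_t^2S=D_t^2Z+D_t\big(R(S,T)S\big)+R(S,T)D_tS. \]
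Both $R(S,T)S$ and $D_tS$ vanish along $s=0$. Applying $D_s$ to \eqref{eq:jacobi} at
$s=0$ therefore yields
\[ D_t^2Z+R(Z,T)T=-(\nabla_SR)(S,T)T, \]
and the right side is zero by \eqref{eq:bianchi}. So $Z(0,\cdot)$ is a Jacobi field.
We have $Z(0,0)=0$ because $\Theta(\cdot,0)$ is a geodesic. We have $D_tZ(0,0)=0$ by
\eqref{eq:swap}, because $T$ is parallel along that geodesic. Thus $Z=0$ along $s=0$,
and \eqref{eq:swap} gives $D_s^2T=0$ there.

These identities say that the curve $s\mapsto\phi_t(v_s)=T(s,t)$ has the same $2$-jet
at $s=0$ as the parallel transport of $\phi_tv$ along $s\mapsto\exp(sw(t))$. This
gives \eqref{eq:commute}.
\end{proof}

The lemma provides many flat-convex functions on the universal cover. For $y\in X$
and $v\in SX$, let $\gamma_v(\tau_y(v))$ be the point of $\gamma_v$ nearest to $y$,
and set
\[ \beta_y(v)=d(y,\gamma_v(\R))^2. \]
The function $t\mapsto d_y^2(\gamma_v(t))$ has second derivative at least $2$. By the
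implicit function theorem, $\tau_y(v)$ and $\beta_y(v)$ are smooth in $(y,v)$.

\begin{lemma}\label{lem:beta}
For every $y\in X$ and every flat pair $(v,w)$ of $X$, we have
$\beta_y''(v,w)\geq2$. Moreover, for each $D>0$ there is a constant $C$ such that
\[ |\beta_y'(v,w)|+|\tau_y'(v,w)|+|\tau_y''(v,w)|\leq C \]
whenever $(v,w)$ is a flat pair and $d(y,\gamma_v(\R))\leq D$.
\end{lemma}

\begin{proof}
Let $p(s)=\Theta(s,\tau_y(v_s))$, so that $\beta_y(v_s)=d_y^2(p(s))$. By Lemma
\ref{lem:jet}, at $s=0$ the curve $p$ has velocity $S+\tau_y'T$, which has norm at
least $1$, and covariant acceleration $\tau_y''T$. The differential of $d_y^2$
vanishes on $T$ at $p(0)$. Hence
\[ \beta_y''(v,w)=\Hess d_y^2(\dot p(0),\dot p(0))\geq2. \]

For the second statement, note that $\beta_y\circ\phi_t=\beta_y$ and
$\tau_y\circ\phi_t=\tau_y-t$. By \eqref{eq:commute}, the three derivatives do not
change when $(v,w)$ is replaced by $(\phi_tv,w(t))$. We may thus assume that the
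footpoint of $v$ is within distance $D$ of $y$. The set of such triples $(v,w,y)$ is
compact modulo $\Gamma$, and the three derivatives are continuous $\Gamma$-invariant
functions of the triple.
\end{proof}

\subsection{Averaging distance functions: Proof of Theorem \ref{thm:convex}}
To obtain a $\Gamma$-invariant function, we will average $\beta_y(v)$ over orbit
points $y$ close to $\gamma_v$. The weights must depend on $v$, and they must be
almost constant in the flat directions, since their derivatives compete with the
convexity of $\beta_y$. A cutoff in the distance from $y$ to $\gamma_v$ does not have
this property. We cut off instead in the amount by which two distant points of
$\gamma_v$ have to be moved for the segment joining them to pass near $y$. This is a
smooth version of the averaging used to prove Adams' theorem that a hyperbolic group
acts amenably on its boundary; see \cite{Ad} and \cite[Section 5.3]{BO}.

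Assume that $\Gamma$ is hyperbolic, and choose $\delta$ such that each side of a
geodesic triangle in $X$ lies within distance $\delta$ of the union of the other two.
Fix an orbit $Y\subset X$ of $\Gamma$, and put
\[ r=\operatorname{diam}M,\qquad D=r+2\delta. \]
Every point of $X$ is within distance $r$ of $Y$. Fix also a smooth function
$\chi\colon\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. In
this subsection, $c$ and $C$ denote positive constants that depend only on these
choices and on $(M,g)$.

For $y\in Y$, let $\rho_y$ be the distance, in the Riemannian product $X\times X$, to
the set
\[ E_y=\{(a,b)\in X\times X : d(y,[a,b])\leq r\}. \]
We smooth it by setting $\hat\rho_y(z)=\int\theta(z,z')\rho_y(z')\,dz'$, where
\[ \theta(z,z')=\frac{\chi(2d(z,z')^2)}{\int\chi(2d(z,z'')^2)\,dz''}. \]
The kernel $\theta$ is smooth, supported where $d(z,z')\leq1$, and invariant under
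the cocompact group $\Gamma\times\Gamma$. It has integral $1$ in $z'$, so for $j=1,2$,
\[ \nabla^j\hat\rho_y(z)=\int\nabla_z^j\theta(z,z')\,
   \big(\rho_y(z')-\rho_y(z)\big)\,dz'. \]
As $\rho_y$ is $1$-Lipschitz, we obtain
\begin{equation}\label{eq:smooth}
|\hat\rho_y-\rho_y|\leq1,\qquad |\nabla\hat\rho_y|+|\Hess\hat\rho_y|\leq C.
\end{equation}

Now let $N>2D+2$ be an integer. For $v\in SX$ and $y\in Y$, define
\[ \sigma_y(v)=\hat\rho_y\big(\gamma_v(-5N),\gamma_v(5N)\big),\qquad
   m_y(v)=\chi\Big(\frac{\tau_y(v)}N\Big)\,\chi\Big(\frac{\sigma_y(v)}N\Big), \]
and
\[ Y(v)=\{y\in Y : |\tau_y(v)|\leq2N,\ \sigma_y(v)\leq2N\}. \]
If $y\notin Y(v)$, then $m_y$ vanishes near $v$. The next lemma is the only step of
the construction that uses hyperbolicity.

\begin{lemma}\label{lem:weights}
The following hold for every $v\in SX$, with constants independent of $N$.
\begin{enumerate}
\item Every $y\in Y(v)$ is within distance $D$ of $\gamma_v([-2N,2N])$. In
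particular, $Y(v)$ has at most $CN$ elements.
\item We have $\sum_{y\in Y}m_y(v)\geq cN$.
\item If $(v,w)$ is a flat pair, then $|m_y'(v,w)|+|m_y''(v,w)|\leq C/N$ for all
$y\in Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $a=\gamma_v(-5N)$ and $b=\gamma_v(5N)$.

(1) Let $y\in Y(v)$. By \eqref{eq:smooth}, there is $(\bar a,\bar b)\in E_y$ with
$d(a,\bar a)$ and $d(b,\bar b)$ at most $2N+2$. The segment $[\bar a,\bar b]$ lies
within distance $2\delta$ of $[\bar a,a]\cup[a,b]\cup[b,\bar b]$, so $y$ is within
distance $D$ of one of these three segments. If it were $[b,\bar b]$, projecting to
$\gamma_v$ would give
\[ |5N-\tau_y(v)|\leq d(b,y)\leq D+2N+2<3N, \]
contrary to $|\tau_y(v)|\leq2N$. The segment $[\bar a,a]$ is excluded in the same
way. Hence $d(y,\gamma_v(\tau_y(v)))\leq D$. It follows that $Y(v)$ is covered by
$4N+1$ balls of radius $D+1$, each containing a bounded number of points of $Y$.

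(2) For each integer $j$ with $|3rj|\leq N-r$, choose $y_j\in Y$ within distance $r$
of $\gamma_v(3rj)$. These points are distinct, and there are at least $N/(6r)$ of
them. Each satisfies $|\tau_{y_j}(v)|\leq N$ and $(a,b)\in E_{y_j}$. The latter gives
$0\leq\sigma_{y_j}(v)\leq1$, so $m_{y_j}(v)=1$.

(3) We may assume that $y\in Y(v)$. By (1) and Lemma \ref{lem:beta}, the derivatives
$\tau_y'$ and $\tau_y''$ at $(v,w)$ are bounded by $C$. By Lemma \ref{lem:jet}, the
curve
\[ s\mapsto\big(\gamma_{v_s}(-5N),\gamma_{v_s}(5N)\big) \]
has speed $\sqrt2$ and zero covariant acceleration at $s=0$, whatever the value of
$N$. So \eqref{eq:smooth} bounds $\sigma_y'$ and $\sigma_y''$ by $C$ as well. The
chain rule now gives the estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Suppose that $\Gamma$ is hyperbolic, and define
\[ m=\sum_{y\in Y}m_y,\qquad p_y=\frac{m_y}m,\qquad h=\sum_{y\in Y}p_y\beta_y. \]
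By Lemma \ref{lem:weights}, the sums are locally finite and $m$ is positive, so $h$
is smooth. The construction is $\Gamma$-equivariant, so $h$ descends to $SM$.

Fix a flat pair $(v,w)$ and evaluate all functions and derivatives there. Lemma
\ref{lem:weights} gives $m\geq cN$ and $|m'|+|m''|\leq C$. Since $0\leq m_y\leq1$,
the formulas
\[ p_y'=\frac{m_y'}m-\frac{m_ym'}{m^2},\qquad
   p_y''=\frac{m_y''}m-\frac{2m_y'm'+m_ym''}{m^2}+\frac{2m_y(m')^2}{m^3} \]
show that $|p_y'|+|p_y''|\leq C/N^2$. Only the points of $Y(v)$ contribute to $h''$.
There are at most $CN$ of them, and they satisfy $\beta_y\leq D^2$ and
$|\beta_y'|\leq C$. Using $\sum p_y=1$ and $\beta_y''\geq2$, we find
\[ h''=\sum_{y\in Y(v)}\big(p_y\beta_y''+2p_y'\beta_y'+p_y''\beta_y\big)
   \geq2-\frac CN. \]
Thus $h$ is flat-convex when $N$ is large.

Conversely, suppose that $\Gamma$ is not hyperbolic, so that $X$ contains a flat
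plane. Let $(v,w)$ be an orthonormal pair tangent to this plane. All its parallel
translates along $s\mapsto\exp(sw)$ are flat pairs. If $h$ were flat-convex, then
$s\mapsto h(v_s)$ would be bounded and strictly convex on $\R$, which is impossible.
\end{proof}

\subsection{The second variation}
We now explain why flat-convexity produces hyperbolic dynamics.

\begin{proposition}\label{prop:anosov}
Let $F_\eps$ be Finsler metrics on $M$, defined for $\eps$ near $0$ and jointly
smooth in $\eps$ and $v\neq0$, with $F_0=|\cdot|$. Suppose that the restriction $h$
of $\partial_\eps F_\eps|_{\eps=0}$ to $SM$ is flat-convex. Then $F_\eps$ is Anosov
for all sufficiently small $\eps>0$.
\end{proposition}

We will show that the index form of $F_\eps$ is uniformly positive. For the relation
between this property and the Anosov property, see Contreras and Iturriaga \cite{CI}.
We need no comparison between the geodesics of $F_\eps$ and those of $g$ over long
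times, because $K\leq0$ makes the energy of $g$ convex along geodesic homotopies of
\emph{arbitrary} curves.

In this subsection, norms, covariant derivatives, curvature and exponential maps all
refer to $g$. Write
\[ L_\eps(u)=\tfrac12F_\eps(u)^2=\tfrac12|u|^2+\eps H_\eps(u). \]
Then $H_\eps(u)$ is jointly smooth in $\eps$ and $u\neq0$, and $H_0=h$ on $SM$. The
geodesic flow of $F_\eps$ is the Euler--Lagrange flow of $L_\eps$ on $\{F_\eps=1\}$.

For $u,a,b\in T_xM$ with $u\neq0$, choose a field $U$ along $s\mapsto\exp(sa)$ with
\[ U(0)=u,\qquad D_sU(0)=b,\qquad D_s^2U(0)=R(a,u)a, \]
and let $Q^\eps_u(a,b)$ be the second derivative of $H_\eps(U(s))$ at $s=0$. By the
chain rule, $Q_u^\eps$ is a quadratic form in $(a,b)$ that depends continuously on
$(\eps,u)$. By \eqref{eq:kernel},
\begin{equation}\label{eq:Q}
Q_v^0(w,0)=h''(v,w)>0\qquad\text{for }(v,w)\in\cP.
\end{equation}

Let $c$ be a regular curve and $J$ a field along it, and write $\dot J=D_tJ$. The
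variation $c_s=\exp(sJ)$ satisfies $D_s\dot c_s=\dot J$ and
$D_s^2\dot c_s=R(J,\dot c)J$ at $s=0$. Therefore
\begin{equation}\label{eq:density}
q_\eps(J):=\frac{\partial^2}{\partial s^2}\Big|_{s=0}L_\eps(\dot c_s)
=|\dot J|^2-R(J,\dot c,\dot c,J)+\eps Q^\eps_{\dot c}(J,\dot J).
\end{equation}
Both $|\dot J|^2$ and $-R(J,\dot c,\dot c,J)$ are nonnegative. We call $J$
\emph{normal} if the fiber derivative of $L_\eps$ at $\dot c(t)$ vanishes on $J(t)$
for all $t$. When $\eps=0$, this means that $J\perp\dot c$.

\begin{lemma}\label{lem:index}
There are $\ell,\kappa,\eps_0>0$ such that, for $0<\eps\leq\eps_0$, every normal
field $J$ along a unit speed $F_\eps$-geodesic $c\colon[0,\ell]\to M$ satisfies
\[ \int_0^\ell q_\eps(J)\,dt\geq\kappa\eps\int_0^\ell\big(|J|^2+|\dot J|^2\big)\,dt. \]
No boundary condition is imposed on $J$.
\end{lemma}

\begin{proof}
By \eqref{eq:Q}, we can choose $\kappa>0$ with $Q_v^0(w,0)>3\kappa$ on the compact
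set $\cP$. Let $\cP_t$ be the set of orthonormal pairs for which
$K(\dot\gamma_v,w(\cdot))$ vanishes on $[-t,t]$. These compact sets decrease to
$\cP$, so $Q_v^0(w,0)>3\kappa$ on $\cP_{t_0}$ for some $t_0>0$. Let $A$ bound
$|Q_v^0(w,0)|$ over all orthonormal pairs, and choose $\ell$ so large that
\[ 3\kappa(\ell-2t_0)-2At_0\geq2\kappa\ell. \]
Then every orthonormal pair with $K(\dot\gamma_v,w(\cdot))=0$ on $[0,\ell]$ satisfies
\begin{equation}\label{eq:average}
\int_0^\ell Q^0_{\dot\gamma_v(t)}(w(t),0)\,dt\geq2\kappa\ell.
\end{equation}

Suppose that no $\eps_0$ works. There are then positive numbers $\eps_n\to0$, unit
speed $F_{\eps_n}$-geodesics $c_n$, and normal fields $J_n$ along them such that
\[ \int_0^\ell\big(|J_n|^2+|\dot J_n|^2\big)\,dt=1,\qquad
   \int_0^\ell q_{\eps_n}(J_n)\,dt<\kappa\eps_n. \]
After passing to a subsequence, $c_n$ converges smoothly to a unit speed geodesic $c$
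of $g$. Using convergent parallel orthonormal frames, we regard the $J_n$ as functions
with values in a fixed Euclidean space. The numbers
\[ a_n=\int_0^\ell Q^{\eps_n}_{\dot c_n}(J_n,\dot J_n)\,dt \]
are bounded, and \eqref{eq:density} gives
\[ 0\leq\int_0^\ell|\dot J_n|^2\,dt-\int_0^\ell R(J_n,\dot c_n,\dot c_n,J_n)\,dt
   <(\kappa-a_n)\eps_n. \]
Thus $a_n<\kappa$, and both integrals in the last display tend to zero.

Since $\dot J_n\to0$ in $L^2$, a subsequence of $J_n$ converges uniformly to a
parallel field $J$ along $c$ with $\ell|J|^2=1$. This field is perpendicular to
$\dot c$. The nonpositive function $R(J,\dot c,\dot c,J)$ has integral zero, so it
vanishes on $[0,\ell]$. Applying \eqref{eq:average} to $J/|J|$, we get
\[ \lim a_n=\int_0^\ell Q^0_{\dot c}(J,0)\,dt\geq2\kappa\ell|J|^2=2\kappa, \]
which contradicts $a_n<\kappa$.
\end{proof}

To pass from this estimate to hyperbolicity we use the following criterion.

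\begin{theorem}[Selgrade \cite{Se}, Churchill--Franke--Selgrade \cite{CFS}]
\label{thm:selgrade}
Consider a continuous flow by linear maps on a vector bundle $E$ over a compact metric
space, covering a chain recurrent flow. If no nonzero vector has a bounded orbit, then
$E$ is the direct sum of two continuous invariant subbundles, one uniformly
exponentially contracted in forward time and the other in backward time.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:anosov}]
Fix $0<\eps\leq\eps_0$. Let $\psi_t$ be the geodesic flow of $F_\eps$, and let $\pi$
be the projection to $M$. Recall that $\psi_t$ is the Reeb flow of the contact form
$\alpha$ obtained by composing $d\pi$ with the fiber derivative of $L_\eps$. It
preserves a volume, so it is chain recurrent. By Theorem \ref{thm:selgrade}, it is
enough to show that a vector $\zeta\in\ker\alpha$ with bounded orbit is zero.

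The field $J(t)=d\pi(d\psi_t\zeta)$ is a bounded normal Jacobi field of $F_\eps$ along
a geodesic $c\colon\R\to M$. Let $I$ be the symmetric bilinear form associated with
$\int_\R q_\eps\,dt$, defined when one of its arguments has compact support. This is
the index form of $L_\eps$ along $c$, so $I(J,V)=0$ for every compactly supported $V$.
Now $q_\eps$ is a quadratic form in $(J,\dot J)$, and its part that is quadratic in
$\dot J$ is the fiber Hessian $G$ of $L_\eps$ at $\dot c$. Expanding, we find for
every compactly supported smooth function $f$ that
\[ I(fJ,fJ)=I(J,f^2J)+\int_\R\dot f^2\,G(J,J)\,dt=\int_\R\dot f^2\,G(J,J)\,dt. \]
Take $f(t)=\chi(t/n)$. The right side is $O(1/n)$, since $J$ and $G$ are bounded. The
field $fJ$ is normal, so summing Lemma \ref{lem:index} over the intervals
$[j\ell,(j+1)\ell]$ gives
\[ I(fJ,fJ)\geq\kappa\eps\int_{-n}^n|J|^2\,dt. \]
Letting $n\to\infty$ shows that $J=0$. As $\zeta$ is determined by $J(0)$ and
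$\dot J(0)$, we conclude that $\zeta=0$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:main}}

\subsubsection*{From hyperbolicity of the group to Anosov metrics}
Assume (1), and let $h$ be a flat-convex function given by Theorem \ref{thm:convex}.
If $(v,w)$ is a flat pair, so is $(-v,w)$. Replacing $h(v)$ by $h(v)+h(-v)$, we may
therefore assume that $h$ is even.

We can approximate $h$ in the $C^2$ topology by even functions that are polynomial of
bounded degree on the fibers. Indeed, this follows from the Weierstrass theorem in
local orthonormal frames and a finite partition of unity on $M$. After multiplying
homogeneous terms by powers of $|v|^2$, such a function takes the form
$P(v,\dots,v)$, where $P$ is a smooth symmetric tensor field of some degree
$2k\geq2$. Since $\cP$ is compact, flat-convexity is a $C^2$ open condition. So we can
choose $P$ to be flat-convex on $SM$.

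For small $|\eps|$, the formula in (2) defines a reversible Finsler metric, and
$\partial_\eps F_\eps|_{\eps=0}=P/(2k)$ on $SM$. Proposition \ref{prop:anosov} proves
(2). It is clear that (2) implies (3).

\subsubsection*{From Anosov metrics to hyperbolicity of the group}
Let $F$ be an Anosov Finsler metric on $M$, with geodesic flow $\psi_t$ and stable and
unstable bundles $E^s$ and $E^u$. The theorem of Klingenberg \cite{Kl}, in the version
of G.~and M.~Paternain \cite{PP}, states that $F$ has no conjugate points, and that
the weak stable and weak unstable bundles contain no nonzero vertical vector. It
follows that the exponential map $\exp^F_x\colon T_xX\to X$ is a $C^1$
diffeomorphism, smooth away from the origin (see \cite[Chapter 9]{BCS}). In
particular, all $F$-geodesics of $X$ are minimizing.

\begin{lemma}\label{lem:cone}
There are $t_1,C,\lambda>0$ with the following property. Let
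$\eta(u)=\exp_x^F(t(u)v(u))$ be a smooth path in $X$, where $F(v(u))=1$ and
$t(u)\geq t_1$. Then
\[ \big|\partial_u\exp^F_x(sv(u))\big|\leq Ce^{-\lambda(t(u)-s)}|\dot\eta(u)|
   \qquad\text{for }0\leq s\leq t(u). \]
\end{lemma}

\begin{proof}
Fix $u$ and put $t=t(u)$. Let $\zeta$ be the vertical vector $\dot v(u)$, and let
$J(s)=d\pi(d\psi_s\zeta)$ be the field to be estimated. Since $\zeta$ lies in the
contact distribution $E^s\oplus E^u$, we can write $d\psi_s\zeta=\zeta_s^-+\zeta_s^+$
with $\zeta_s^-\in E^s$ and $\zeta_s^+\in E^u$.

The vertical bundle makes a uniformly positive angle with $E^s$, so
$|\zeta_0^-|\leq C|\zeta_0^+|$. Hence $|\zeta_s^-|\leq Ce^{-2\lambda s}|\zeta_s^+|$
for $s\geq0$, where $\lambda$ is the rate in the Anosov estimates. As $d\pi$ is
injective on $E^u$, this gives $|\zeta_t^+|\leq C|J(t)|$ provided that $t_1$ is large
enough. Therefore
\[ |J(s)|\leq C|\zeta_s^+|\leq Ce^{-\lambda(t-s)}|\zeta_t^+|
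   \leq Ce^{-\lambda(t-s)}|J(t)|. \]
Finally, $J(t)$ is the normal component of $\dot\eta(u)$, so
$|J(t)|\leq C|\dot\eta(u)|$.
\end{proof}

Suppose that $X$ contains a flat plane, and let $\eta$ be a circle of radius $\varrho$
in it. Join the points of $\eta$ by $F$-geodesics from a point $x$ far from $\eta$. By
Lemma \ref{lem:cone}, the resulting disc has area at most $C\varrho$, with $C$
independent of $\varrho$. Its image under the $1$-Lipschitz projection to the plane
covers the Euclidean disc bounded by $\eta$. Thus $\pi\varrho^2\leq C\varrho$ for all
$\varrho$, which is absurd. So $X$ has no flat plane, and $\Gamma$ is hyperbolic. This
proves $(3)\Rightarrow(1)$ and completes the proof of Theorem \ref{thm:main}. \qed

\section{Applications}\label{sec:app}

\subsection{Pairs of boundary points}

\begin{proof}[Proof of Corollary \ref{cor:boundary}]
Let $F$ be a reversible Anosov Finsler metric given by Theorem \ref{thm:main}, and let
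$d_F$ be its distance on $X$. All its geodesics are minimizing, so the geodesic flow
on the unit bundle of $X$ is free and proper. The orbit space $\mathcal G$ is thus a
smooth manifold, and the differential of the contact form descends to a
$\Gamma$-invariant symplectic form on it.

Since $(X,d_F)$ is a proper geodesic hyperbolic space quasi-isometric to $\Gamma$, the
endpoint map $\mathcal G\to\partial^2\Gamma$ is equivariant, continuous, proper and
onto (see \cite[III.H.3]{BH}). It remains to show that it is injective.

Let $c_1,c_2$ be unit speed geodesics with the same endpoints. Then
$d_F(c_1(t),c_2(t))$ is bounded on $\R$. Let $e_n$ be the unit speed geodesic starting
at $c_1(-n)$ and ending at $c_2(n)$. Its length is $2n+O(1)$. Applying Lemma
\ref{lem:cone} with $x=c_1(-n)$ to the segment from $c_1(n)$ to $c_2(n)$, we get
$d_F(c_1(0),e_n(n))\to0$. Applying it with $x=c_2(n)$ to the segment from $c_1(-n)$ to
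$c_2(-n)$, and using reversibility, we get $d_F(e_n(n),c_2(\R))\to0$. Hence $c_1(0)$
lies on $c_2$. The same argument applies to every point of $c_1$, so $c_1$ and $c_2$
define the same point of $\mathcal G$.
\end{proof}

\subsection{Families of metrics}

\begin{proof}[Proof of Theorem \ref{thm:families}]
We work with even, positively $1$-homogeneous smooth functions on the complement of
the zero section of $TM$. Call such a function flat-convex for $g_b$ if its
restriction to the unit bundle of $g_b$ is. The set
\[ \cP_B=\{(b,v,w) : b\in B,\ (v,w)\text{ is a flat pair of }g_b\} \]
is compact. Consequently, a function that is flat-convex for $g_b$ is also flat-convex
for all nearby parameters.

For $b\notin B_0$, Theorem \ref{thm:convex} provides an even function that is
flat-convex over a neighborhood of $b$, and we take this neighborhood disjoint from
$B_0$. For $b\in B_0$ there is no flat pair, so the zero function is flat-convex over
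a neighborhood of $b$. Extract a finite subcover and combine these functions by a
partition of unity on $B$. We obtain a continuous family $h_b$ such that $h_b$ is
flat-convex for $g_b$, and $h_b=0$ for $b\in B_0$. Set
\[ F_{b,\eps}(v)=|v|_{g_b}+\eps h_b(v). \]
These are reversible Finsler metrics for small $\eps$, uniformly in $b$.

The constants of Lemma \ref{lem:index} can also be chosen uniformly in $b$. In its
proof, choose $\kappa$, $t_0$ and $A$ using the compact set $\cP_B$ and the
corresponding compact sets of triples $(b,v,w)$. In the argument by contradiction,
pass in addition to a subsequence along which the parameters $b_n$ converge. The rest
of that proof is unchanged. The proof of Proposition \ref{prop:anosov} then shows that
$F_{b,\eps}$ is Anosov for all $b\in B$ and $0<\eps\leq\eps_0$.
\end{proof}

\end{document}
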